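\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\title{Novikov Incidence Coefficients in Generic Families\\ of Gradient Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Novikov conjectured that the incidence coefficients of the complex of a closed Morse 1-form grow at most exponentially, and Arnold stated the conjecture for generic gradients. We disprove it when ``generic'' has the meaning that Arnold proposed for growth problems: almost every member of a generic finite-parameter family. Every nonzero real cohomology class of degree one on a closed manifold of dimension at least six contains a Morse form with the following property. For any number of parameters there is an open set of families of metrics in which a generic $C^\infty$ family has, for almost every parameter, an incidence coefficient exceeding any prescribed sequence infinitely often. The main tool is a horseshoe in which robust control of 2-jets yields control of the jets of all orders.
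\end{abstract}

\section{Introduction}

Let $X$ be a closed connected manifold of dimension $m$, and let $\omega$ be a Morse form on $X$, that is, a closed 1-form which is locally the differential of a Morse function. A Riemannian metric $g$ determines the vector field $v=-\operatorname{grad}_g\omega$. Every zero $p$ of $\omega$ has a stable manifold $W^s(p)$ and an unstable manifold $W^u(p)$, with $\dim W^u(p)=\ind p$. We call $g$ \emph{Morse--Smale} if all stable and unstable manifolds meet transversally.

Suppose for the moment that $\omega$ has integer periods, so that it becomes exact on an infinite cyclic covering with generator $t$. Take zeros $q,p$ with $\ind q=\ind p+1$, and choose lifts $\bar q,\bar p$ and orientations. For a Morse--Smale metric, finitely many trajectories run from $\bar q$ to $\bar pt^j$. If $n_j(q,p)$ is their algebraic number, the series
\[
n(q,p)=\sum_j n_j(q,p)\,t^j \tag{1.1}
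\]
are the matrix entries of the boundary operator of the Novikov complex \cite{N1}.

The homology of this complex gives the Novikov inequalities. Fan and Jost \cite{FJ} extended these inequalities to flows carrying a cocycle, with isolated invariant sets in place of zeros. Such inequalities do not bound the number of connecting orbits from above, and the introduction of \cite{FJ} mentions the growth of the numbers $n_j(q,p)$ as a separate question.

Novikov conjectured that
\[
|n_j(q,p)|\le Ce^{Cj}, \tag{1.2}
\]
so that (1.1) converges near $t=0$. The history is told in \cite[Chapter 1]{P3}. The conjecture was first made for all Morse--Smale gradients, and it appears for analytic forms in \cite{N2}. Arnold \cite[p.~83]{A1} stated it for generic gradients and for the total number of trajectories. It led him to study the intersections $F^j(S)\cap Y$, where $F$ is a diffeomorphism and $S,Y$ are submanifolds. For a fixed $F$ he proved an exponential bound for almost every member of a sufficiently rich finite-parameter family of positions of the submanifolds \cite{A1,A2}. Exceptional positions can give arbitrarily fast growth, even for analytic maps \cite{Ko}.

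The published results on (1.2) support the conjecture. Pajitnov proved that (1.1) is a rational function for a $C^0$-open and dense set of transverse gradients \cite{P1}, and that the total number of trajectories is exponentially bounded for a $C^0$-dense set \cite{P2}. Burghelea and Haller \cite{BH} obtained $C^0$-density of exponential volume growth of the unstable manifolds, and used this growth condition to relate the Novikov complex to spectral geometry. The radius of convergence of (1.1) can be an arbitrarily small positive number \cite{P4}. We know of no published counterexample to (1.2).

For growth problems, Arnold proposed the following meaning of ``with probability one'' (see \cite{KH}): the property holds for Lebesgue almost every parameter in a Baire generic finite-parameter family. A set of counterexamples, even a residual one, does not refute such a statement, because a family can meet it in a set of measure zero. For periodic points of diffeomorphisms, Kaloshin \cite{Ka} found locally residual sets with superexponential growth. Berger \cite{B2} later refuted the exponential bound in Arnold's sense, in finite smoothness.

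The goal of this paper is to refute (1.2) in Arnold's sense, up to and including the class $C^\infty$. Let $m\ge6$ and $0\ne\xi\in H^1(X;\R)$. Theorem \ref{main} provides a Morse form in the class $\xi$, two zeros $q,p$, and for every $k\ge1$ an open set of $k$-parameter families of metrics, with the following property.
\begin{quote}
\emph{Given any sequence $(N_j)$, a generic family $(g_a)$ in this open set is Morse--Smale for almost every $a$, and for almost every $a$ we have $|n_j(q,p)|>N_j$ for infinitely many $j$.}
\end{quote}
One open set serves for all classes $C^r$ with $5\le r\le\infty$. The same proof shows that Arnold's theorem on intersections fails when the diffeomorphism is allowed to depend on the parameters (Theorem \ref{inter}). We do not treat dimensions $m\le5$, analytic data, or prevalence in the sense of \cite{KH}.

In our construction, $n_j(q,p)$ is the linking number of a 2-sphere $K$ with the $j$-th image of a sphere $S$ under a return map. If the two spheres share an arc, winding one around the other along this arc changes the linking number by any desired amount, at arbitrarily small cost. The difficulty is to produce a shared arc for all parameters in a cube by a $C^\infty$-small perturbation. This requires contact of arbitrarily high order, both along the arc and in the parameters.

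The parablenders of Berger \cite{B1}, built on the blenders of Bonatti and D\'\i az \cite{BD}, give contact up to an order that is fixed when the open set is chosen. We obtain all orders from one open set (Theorem \ref{flat}). Our horseshoe only allows us to prescribe 2-jets. After rescaling by a small factor $\ell$, however, the uncontrolled terms contribute $O(\ell^2)$ per step, while the quadratic terms act at the rate $\ell$. In $O(1/\ell)$ steps the latter reach jets of every order.

Several ingredients have precedents. A multiplier that depends on the parameter is used to reach higher jets by Berger, Crovisier and Pujals \cite{BCP}. Rescaled long compositions of maps close to the identity occur in the work of Turaev \cite{T} and of Asaoka, Shinohara and Turaev \cite{AST}. Creating fast growth by an oscillating perturbation of a flat contact is the usual device, as in \cite{A2,Ka,B2}. Connections between zeros of equal index are used to change the Novikov complex in \cite{LM}.

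\medskip
\noindent{\bf Structure of this paper}\\[4pt]
1 Introduction\\
2 Basic results about graphs and linking numbers\\
\indent 2.1 Derivatives of iterated graphs\\
\indent 2.2 Twisting along an arc\\
3 Systems carrying a controlled horseshoe\\
\indent 3.1 The model\\
\indent 3.2 Label maps\\
\indent 3.3 Control of jets\\
\indent 3.4 Contact of arbitrary order\\
4 Growth of Novikov incidence coefficients\\
\indent 4.1 Growth of linking numbers\\
\indent 4.2 Gradient flows carrying a controlled horseshoe\\
\indent 4.3 The exponential growth conjecture in generic families\\
\indent 4.4 Application to the dynamics of intersections\\
References\\
Appendix

\section{Basic results about graphs and linking numbers}

\subsection{Derivatives of iterated graphs}

Let $H_n(e,w)=(\phi_n(e,w),\Gamma_n(e,w))$, $n\ge0$, be smooth maps between domains in Euclidean spaces. Let $w=\sigma_n(e)$ be smooth graphs such that $H_n$ maps a part of the $n$-th graph onto the next one. Denote by $\psi_n$ the inverse of $e\mapsto\phi_n(e,\sigma_n(e))$. We assume:
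\begin{enumerate}
\item[(a)] for each $s\ge1$, the derivatives of order $s$ of $\sigma_0$ and of the $H_n$ are bounded, uniformly in $n$;
\item[(b)] $D\sigma_n$ and $D\psi_n$ are uniformly bounded;
\item[(c)] the operator $E_n=\partial_w\Gamma_n-D\sigma_{n+1}\,\partial_w\phi_n$ has norm at most $2/3$.
\end{enumerate}
Differentiating $\sigma_{n+1}(\phi_n(e,\sigma_n(e)))=\Gamma_n(e,\sigma_n(e))$ gives, for $s\ge2$,
\begin{equation}\label{rec}
D^s\sigma_{n+1}(e)=E_n\,D^s\sigma_n(\psi_n(e))\circ(D\psi_n(e))^{\otimes s}+\mathcal R_{n,s}.
\end{equation}
Here $\mathcal R_{n,s}$ is a universal polynomial in $D\psi_n$, the derivatives of $H_n$ of orders $1,\dots,s$, and the derivatives of $\sigma_n,\sigma_{n+1}$ of orders $1,\dots,s-1$. Its only term free of derivatives of $\sigma_n$ and $\sigma_{n+1}$ is $\partial_e^s\Gamma_n\circ(D\psi_n)^{\otimes s}$.

\begin{lemma}\label{graph}
Let $r\ge1$, $C_0\ge1$, and $1\le\kappa^r\le5/4$. Suppose that a backward orbit $e_i=\psi_i(e_{i+1})$, $0\le i<n$, satisfies
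\[
\|D(\psi_i\circ\dots\circ\psi_{l-1})(e_l)\|\le C_0\kappa^{l-i}\qquad(0\le i<l\le n).
\]
Then $\|D^s\sigma_l(e_l)\|\le C$ for $1\le s\le r$ and $l\le n$. The constant $C$ depends only on $r$, $C_0$ and the bounds in {\rm(a)} and {\rm(b)}.
\end{lemma}

\begin{proof}
The case $s=1$ is (b). If the claim holds for the orders below $s$, then $\mathcal R_{i,s}$ is bounded along the orbit. Iterating \eqref{rec} bounds $\|D^s\sigma_l(e_l)\|$ by a constant times $\sum_{i\ge0}(2/3)^iC_0^s\kappa^{si}$, and this series has ratio at most $5/6$.
\end{proof}

\subsection{Twisting along an arc}

Let $d\ge5$. We write the points of $\R^d$ as
\[
(x,y,u,z)\in\R\times\R^{d-4}\times\R\times\C .
\]
If $\Sigma\subset\R^d$ is a closed oriented submanifold of dimension $d-3$ and $K$ is a 2-cycle disjoint from it, then $\lk(\Sigma,K)$ denotes the intersection number of $\Sigma$ with a 3-chain bounded by $K$. It does not change under small deformations of $\Sigma$ and $K$.

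Let $\bar x(u)$ and $\Delta(u)$ be smooth functions on $[-\rho,\rho]$, with values in $\R$ and $\C$. Consider the tube
\[
U=\{y=0,\ |u|\le\rho,\ |x-\bar x(u)|\le\rho',\ |z-\Delta(u)|\le\rho'\}.
\]
Let $\chi$ be a cut-off function with values in $[0,1]$, with support in $(-1,1)$ and with $\chi(0)=1$. Let $\varphi$ be a smooth function equal to $0$ near $-\rho$ and to $1$ near $\rho$.

\begin{lemma}\label{twist}
Suppose that $\Sigma$ meets $U$ exactly in the arc $x=\bar x(u)$, $z=\Delta(u)$, and is transverse to $\{y=0\}$ along this arc. Let $K^1,K^2$ be closed oriented surfaces that agree outside $U$ and are given in $U$ by
\[
z=\Delta(u)+\eps\,\chi\Big(\frac{x-\bar x(u)}{\rho'}\Big)e^{2\pi\sqrt{-1}\,w_i\varphi(u)}\qquad(i=1,2),
\]
where $0<\eps<\rho'$ and $w_i\in\Z$. Then the cycle $K^1-K^2$, with the common part outside $U$ cancelled, is disjoint from $\Sigma$, and $\lk(\Sigma,K^1-K^2)=\pm(w_1-w_2)$.
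\end{lemma}

\begin{proof}
At $x=\bar x(u)$ both graphs have $|z-\Delta(u)|=\eps$, so they miss the arc. The linear homotopy between the graphs is a 3-chain in $U$ with boundary $K^1-K^2$. By transversality, its intersection number with $\Sigma$ is, up to sign, its intersection number with the arc inside $\{y=0\}$. The latter is the algebraic number of zeros of
\[
(u,s)\longmapsto(1-s)e^{2\pi\sqrt{-1}\,w_1\varphi(u)}+se^{2\pi\sqrt{-1}\,w_2\varphi(u)}
\]
on $[-\rho,\rho]\times[0,1]$. This is the winding number along the boundary, which is $\pm(w_1-w_2)$.
\end{proof}

\section{Systems carrying a controlled horseshoe}

Fix $d\ge5$ and $k\ge1$, and let $A=[-1,1]^k$. For $a\in A$ we use the abbreviations
\[
c=(u,z),\qquad \tau=(c,a),\qquad t=(u,a).
\]
A family of maps is regarded as a single map that preserves $a$, and all $C^r$ norms include derivatives in $a$.

\subsection{The model}

Let $\mathcal P$ be the space of polynomial maps $\R^3\times\R^k\to\R^3$ of degree at most two, with a fixed norm. By compactness there is a finite set $\{Q_\alpha:\alpha\in\A_1\}\subset\mathcal P$ with the following property. For every $a_0\in A$ and every $P\in\mathcal P$ with $|P|\le1$, some $\alpha\in\A_1$ satisfies
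\begin{equation}\label{net}
|P+Q_\alpha(\cdot\,,a_0+\cdot)|\le1/4 .
\end{equation}
Let $\{z_\alpha:\alpha\in\A_2\}$ be a finite $1/4$-dense subset of the closed unit disc in $\C$. Our alphabet is $\A=\{0\}\sqcup\A_1\sqcup\A_2$. Define
\[
f_\alpha(c,a)=\begin{cases}
c,&\alpha=0,\\
c+\eta\,\chi_0(c)\,Q_\alpha(c,a),&\alpha\in\A_1,\\
\big(u/2,\ 2(z-z_\alpha)\big),&\alpha\in\A_2,
\end{cases}
\]
where $\chi_0$ has compact support and equals $1$ for $|c|\le7$. Put
\[
G^0_\alpha(x,y,c)=\big(\mu(x-x_\alpha),\ y_\alpha+y/\mu,\ f_\alpha(c,a)\big),
\]
\[
R_\alpha=\{|x-x_\alpha|\le3/\mu,\ |y|\le3,\ |c|\le6\}.
\]
We also use one further box $R_*$ of this form. The number $\mu\ge10$ is so large that the following choices are possible. The points $x_\alpha\in[-\frac12,\frac12]$, for $\alpha\in\A_1\cup\A_2\cup\{*\}$, are at mutual distances at least $7/\mu$. The points $y_\alpha$, for $\alpha\in\A$, satisfy $|y_\alpha|\le\frac12$ and are also at mutual distances at least $7/\mu$. The box $R_0$ has $x_0=0$ and lies in a separate copy of $\R^d$.

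The constant $\eta>0$ is small, and a constant $\delta>0$ will be chosen much smaller still. The conditions on $\eta$ and $\delta$ below are finite in number and depend only on the model.

Take round closed balls in $\R^d$, each in the interior of the preceding one, with
\[
B\supset B'\supset B_S\sqcup B'',\qquad B''\supset B_T\sqcup B_0\sqcup B_H .
\]
Rescale the coordinates on $B_H$ so that its interior contains the boxes $R_\alpha$ with $\alpha\ne0$ and all the sets $G^0_\alpha(R_\alpha)$. Let $S^0\subset\inn B_S$ and $K^0\subset\inn B_T$ be any embedded oriented spheres of dimensions $d-3$ and $2$. Identify a neighborhood of $R_0$, preserving orientation, with a small open subset of $B_T$ in which $K^0$ is given by $y=0$, $z=0$.

\begin{lemma}\label{model}
There is a smooth family $F^0_a$ of diffeomorphisms of $B$, isotopic to the identity relative to a neighborhood of $\partial B$ and smoothly in $a$, such that:
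\begin{enumerate}
\item[\rm(1)] $F_a^0(B')\subset\inn B''$ and $F^0_a(B_T\cup B_0)\subset\inn B_0$;
\item[\rm(2)] $(F^0_a)^{-1}=G^0_\alpha$ near $R_\alpha$, for every $\alpha\in\A$;
\item[\rm(3)] $F^0_a(S^0)$ contains $\{x=x_*,\,z=0\}$ in a neighborhood of $R_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prescribe $F^0_0$ on finitely many disjoint cells. It maps $G_\alpha^0(R_\alpha)$ to $R_\alpha$ as in (2), a small box around a point of $S^0$ to $R_*$ as in (3), and $B_T,B_0$ to disjoint balls in $\inn B_0$. These embeddings can be taken orientation preserving, and their images are disjoint and lie in $\inn B''$. First contract $B'$ into $\inn B''$ by an isotopy. Then move the images of the cells to the prescribed positions by an isotopy supported in $\inn B''$, using the disc theorem \cite[Chapter 8]{H}. Since $A$ is convex, isotopy extension with parameters gives $F^0_a$ for all $a$.
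\end{proof}

A \emph{system} is a family $(F_a,S_a,K_a)_{a\in A}$ consisting of embeddings $F_a:B'\to\inn B'$ and embedded oriented spheres $S_a,K_a$ of dimensions $d-3$ and $2$. If it is $C^4$-close to $(F_a^0,S^0,K^0)$, then a $C^4$-small change of coordinates near $R_0$, depending on $a$, gives $K_a\cap R_0=\{y=0,\,z=0\}$. We always use these coordinates.

\begin{definition}\label{def}
A smooth system \emph{carries a controlled horseshoe} if it is so close to $(F^0_a,S^0,K^0)$ in $C^4$ that property {\rm(1)} of Lemma \ref{model} persists, $F_a^{-1}$ is $\delta$-close to $G^0_\alpha$ in $C^4$ on each $R_\alpha$, and $F_a(S_a)\cap R_*$ contains a graph over $(y,u)$ that is $\delta$-close in $C^1$ to $\{x=x_*,\,z=0\}$.
\end{definition}

This is a $C^4$-open condition. Nothing is assumed about the size of the higher derivatives.

Fix such a system for the rest of Section 3. Cutting off $F_a^{-1}-G^0_\alpha$, we get smooth maps $G_\alpha$, defined on all of $\R^d\times A$ and $C\delta$-close to $G_\alpha^0$ in $C^4$. Their derivatives of every positive order are bounded, and they agree with $F_a^{-1}$ on the \emph{inner boxes}
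\[
\{|x-x_\alpha|\le2/\mu,\ |y|\le2,\ |c|\le4\}.
\]
In the same way we extend the graph in $R_*$ to a graph $V^0$ over all $(y,u,a)$. We work with these extensions and check at the end that the orbits used stay in the inner boxes.

\subsection{Label maps}

Consider a word $\alpha_0\alpha_1\dots$ with $\alpha_0=0$ and $\alpha_n\in\A_1$ for $n\ge1$. Let $\Pi_0=\{y=0,\,|x|\le1\}$, foliated by the segments $\tau=\mathrm{const}$. Define
\[
\Pi_{n+1}=G_{\alpha_n}(\Pi_n)\cap\{|x|\le1\},
\]
with the image foliation. We shall see that $\Pi_n$ is a graph $y=Y_n(x,\tau)$ over $[-1,1]\times\R^3\times A$, and that each leaf is a graph over $x\in[-1,1]$. The \emph{label} of a leaf is its value of $\tau$ at $x=0$. We write $\lambda_n(x,\tau)$ for the label of the leaf through the point of $\Pi_n$ over $(x,\tau)$. The map $G_{\alpha_n}$ sends leaves across leaves, so it induces a map $g_n$ on labels. This map preserves $a$ and depends only on $\alpha_0,\dots,\alpha_n$.

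\begin{lemma}\label{label}
{\rm(1)} The graphs $\Pi_n$ exist, and $|Y_n|\le1$. Their slopes and the slopes of their leaves are $O(\delta)$, and $\|g_n-f_{\alpha_n}\|_{C^3}=O(\delta)$. The constants depend only on the model.

{\rm(2)} Let $r\ge1$ and $1\le\kappa^r\le5/4$. Suppose that labels $\tau_i=g_i^{-1}(\tau_{i+1})$, $0\le i<n$, satisfy
\[
\|D(g_i^{-1}\circ\dots\circ g_{l-1}^{-1})(\tau_l)\|\le4\kappa^{l-i}\qquad(0\le i<l\le n).
\]
Then the derivatives of orders $1,\dots,r$ of $Y_n$ and $\lambda_n$ along the leaf $\tau_n$, and those of $g_n$ at $\tau_n$, are bounded by a constant depending only on $r$ and the system.
\end{lemma}

\begin{proof}
Let $W=(W_y,W_c)$ denote the slope $(dy/dx,dc/dx)$ of a line. The map $G_\alpha$ acts on points together with slopes. Put $e=(x,\tau)$ and $w=(y,W)$. The $w$-component $\Gamma$ of this action is $O(\delta)$-close in $C^3$, for $|W|\le1$, to
\[
\big(y_\alpha+y/\mu,\ W_y/\mu^2,\ D_cf_\alpha\,W_c/\mu\big).
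\]
The foliated graph $\Pi_n$ is described by $\sigma_n(e)=(Y_n(e),W_n(e))$, where $W_n$ is the slope of the leaf. We have $\sigma_0=0$.

If $|DY_n|\le1$, the contraction principle shows that the map $\psi_n$ of Section 2.1 is defined on the whole strip $|x|\le1$. It is $O(\delta)$-close in $C^1$ to $(x,\tau)\mapsto(x_{\alpha_n}+x/\mu,\,f_{\alpha_n}^{-1}(\tau))$. Thus $\|D\psi_n\|\le1.1$ for small $\eta$. In the supremum norm,
\[
|W_{n+1}|\le\tfrac12|W_n|+C\delta,\qquad |D\sigma_{n+1}|\le\tfrac12|D\sigma_n|+C(\delta+|W_n|).
\]
By induction $W_n$ and $D\sigma_n$ are $O(\delta)$, and $|Y_n|\le1$. Hence (a)--(c) of Section 2.1 hold, with $\|E_n\|\le1/2$. The derivatives $\partial^s_e\Gamma$ are $O(\delta+|W|)$ for $s\le3$, and $1.1^3/2<1$. Therefore \eqref{rec} gives first $D^2\sigma_n=O(\delta)$ and then $D^3\sigma_n=O(\delta)$.

The function $\lambda_n$ is obtained by integrating the slope field back to $x=0$. So $\lambda_n(x,\tau)-\tau=O(\delta)$ in $C^3$. Part (1) now follows from the formula
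\begin{equation}\label{gn}
g_n^{-1}(\tau)=\lambda_n(\psi_n(0,\tau)).
\end{equation}

For (2), use $x$ and the label as coordinates on each $\Pi_i$. This change of coordinates is uniformly close to the identity in $C^1$. In the new coordinates $\psi_i$ has the triangular form $(x,\tau)\mapsto(\zeta_i(x,\tau),g_i^{-1}(\tau))$, with $|\partial_x\zeta_i|\le1/2$ and $|\partial_\tau\zeta_i|\le1$. Summing a geometric series, we see that the backward orbit of every point of the leaf $\tau_n$ satisfies the hypothesis of Lemma \ref{graph}, with an absolute constant $C_0$. Thus $\sigma_n$ has bounded derivatives up to order $r$ along the whole leaf. The variational equations give the same for $\lambda_n$. The inverse function theorem and \eqref{gn} give it for $g_n$.
\end{proof}

\subsection{Control of jets}

Fix $a_0\in\inn A$. A \emph{chart} is a map
\[
\theta(c,a)=(c+P(c,a),\ a_0+a),\qquad P\in\mathcal P,\quad |P|\le\eta .
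\]
We take $\eta$ so small that, on the unit ball, every chart is $1/100$-close to a translation in $C^1$, and $|P(0)|\le1/2$. A \emph{move} is a map $h(c,a)=(c+Q(c,a),a)$ with $Q\in\mathcal P$, $Q(0)=0$ and $|Q|\le\eta'$. The constant $\eta'>0$ is chosen in the next proof.

\begin{lemma}\label{move}
Let $\alpha_0,\dots,\alpha_{n-1}$ be given, where $n\ge1$. For every chart $\theta_n$ and every move $h_n$ there are $\alpha_n\in\A_1$ and a chart $\theta_{n+1}$ such that $\theta_{n+1}^{-1}\circ g_n\circ\theta_n$ and $h_n$ have the same 2-jet at $0$.
\end{lemma}

\begin{proof}
For any choice of $\alpha_n$, let $\theta_{n+1}$ be the Taylor polynomial of degree two of $g_n\circ\theta_n\circ h_n^{-1}$ at $0$. The 2-jets then agree as required. By Lemma \ref{label}(1), the polynomial $P_{n+1}$ of $\theta_{n+1}$ is
\[
P_{n+1}=P_n+\eta\,Q_{\alpha_n}(\cdot\,,a_0+\cdot)+O(\eta^2+\eta'+\delta).
\]
Choose $\alpha_n$ by \eqref{net}, applied to $P_n/\eta$. Then $|P_{n+1}|\le\eta/4+O(\eta^2+\eta'+\delta)$. This is at most $\eta$ if $\eta$ is small and $\eta',\delta$ are small compared with $\eta$.
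\end{proof}

We start with $\theta_0(c,a)=(c,a_0+a)$ and $h_0=\id$. Since $g_0=\id+O(\delta)$, the Taylor polynomial $\theta_1$ of $g_0\circ\theta_0$ is a chart. After that, Lemma \ref{move} lets us perform any sequence of moves, and each move may be chosen in the light of the earlier steps.

We need three kinds of moves. They fix $t=(u,a)$ and act on $z$ by
\begin{center}
\begin{tabular}{ll}
\emph{shears}: & $z\mapsto(1+\beta(t))z$,\\
\emph{translations}: & $z\mapsto z+b(t)$,\\
the \emph{dilation}: & $z\mapsto\Lambda z$.
\end{tabular}
\end{center}
Here $\beta:\R^{1+k}\to\R$ and $b:\R^{1+k}\to\C$ are sufficiently small linear maps, and $\Lambda>1$ is a fixed number close to $1$.

Now fix $r\ge1$. Let $\mathcal J$ be the space of $r$-jets at $t=0$ of functions $\R^{1+k}\to\C$ that vanish at $0$. Its norm is the maximum of the norms of the derivatives.

\begin{lemma}\label{span}
There are arbitrarily small linear forms $\beta_1,\dots,\beta_{\nu_0}$ such that every $J\in\mathcal J$ is the $r$-jet of $\sum_\nu b_\nu(t)e^{-\beta_\nu(t)}$, for some linear maps $b_\nu$ with $|b_\nu|\le C|J|$.
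\end{lemma}

\begin{proof}
Let $\beta$ range over a neighborhood of $0$. The $r$-jets of $e^{-\beta(t)}$ span a subspace that contains their derivatives in $\beta$ at $\beta=0$, hence all monomials of degree at most $r$. Choose a basis among these jets. Write $J=\sum_it_iJ_i$, where the $t_i$ are the coordinates of $t$, and expand each $J_i$ in the basis.
\end{proof}

Let $M$ be a large integer, and put $\ell=1/M$. We rescale the charts by $\ell$ and write
\[
\hat g_n(\tau)=\ell^{-1}\theta_{n+1}^{-1}g_n\theta_n(\ell\tau),\qquad\hat h_n(\tau)=\ell^{-1}h_n(\ell\tau).
\]
The rescaled shear is $z\mapsto(1+\ell\beta(t))z$. Translations and the dilation keep their form.

A \emph{block} with data $b_1,\dots,b_{\nu_0}$ is the following sequence of moves. For $\nu=1,\dots,\nu_0$ in turn, perform $M$ shears by $\beta_\nu$, the translation by $b_\nu$, and $M$ shears by $-\beta_\nu$. Then perform the dilation. We have $(1-\ell\beta)^M=e^{-\beta}+O(\ell)$ and $(1-\ell^2\beta^2)^M=1+O(\ell)$. So the composition of the rescaled moves of a block is $O(\ell)$-close, with all derivatives on bounded sets, to
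\begin{equation}\label{Tb}
T_b(t,z)=\Big(t,\ \Lambda\Big(z+\sum_\nu b_\nu(t)e^{-\beta_\nu(t)}\Big)\Big).
\end{equation}
After the initial step we perform
\[
L=\big\lceil 2r(r+1)\log M/\log\Lambda\big\rceil
\]
blocks. Let $\Phi_l$ be the composition of the maps $\hat g_n$ in the $l$-th block. It fixes the origin. The image of $\{z=0\}$ under $\Phi_l\circ\dots\circ\Phi_1\circ\hat g_0$ will be a graph over $t$ near the origin, and we denote its $r$-jet by $J_l\in\mathcal J$.

From now on $a_0$ ranges over a compact set $A'\subset\inn A$. Constants in $O(\ell)$ may depend on the system, on $r$ and on $A'$, but not on $\ell$, $a_0$ or the word.

\begin{proposition}\label{blocks}
For large $M$, the data of the blocks can be chosen so that the following hold.
\begin{enumerate}
\item[\rm(1)] On the ball of radius $10$, the maps $\Phi_l^{\pm1}$ are $O(\ell)$-close in $C^{r+1}$ to $(t,z)\mapsto(t,\Lambda^{\pm1}z)$, and $\hat g_0$ is $O(\ell)$-close in $C^{r+1}$ to the identity.
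\item[\rm(2)] $J_l=O(\ell)$ for $0\le l\le L$.
\item[\rm(3)] Let $n$ be the final time and $|\tau|\le10$. Along the leaf with label $\theta_n(\ell\tau)$, the derivatives of $Y_n$ and $\lambda_n$ up to order $r+2$ are bounded independently of $\ell$. The backward orbit of $\tau$ under the maps $\hat g_i$ stays in a ball whose radius is independent of $\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed by induction on the blocks. Suppose that the data of the present block and of all earlier ones satisfy $|b_\nu|\le\ell^{1/2}$.

\emph{Step 1: estimates of low order.} The maps $\theta_{n+1}^{-1}g_n\theta_n$ have the same 2-jets as the $h_n$. By Lemma \ref{label}(1), they and their inverses have bounded third derivatives. By Taylor's formula,
\begin{equation}\label{low}
\hat g_n^{\pm1}-\hat h_n^{\pm1}=O(\ell^2)\quad\text{in }C^1\text{ on each fixed ball}.
\end{equation}
A block has $O(1/\ell)$ steps. All but a bounded number of its maps $\hat h_n^{\pm1}$ are $\id+O(\ell)$, with all derivatives, and the others are bounded linear maps. Compare a composition of consecutive maps $\hat g_n$ within one block with the corresponding composition of the $\hat h_n$. At a shear step the difference $\epsilon$ between the two becomes at most
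\begin{equation}\label{gron}
(1+C\ell)\epsilon+C\ell^2,
\end{equation}
and at any other step it becomes at most $C\epsilon+C\ell^2$. The two compositions therefore differ by $O(\ell)$ on each fixed ball. The same holds for their inverses.

\emph{Step 2: backward orbits.} We claim that for each $R$ there is $R'$, independent of $\ell$, such that for small $\ell$ the backward orbit of a point of norm at most $R$, taken at any time, stays in the ball of radius $R'$.

Inside one block, the compositions of consecutive maps $\hat h_n^{-1}$ are bounded on bounded sets, uniformly in $\ell$. By Step 1, the orbit reaches the beginning of its block in a ball of some fixed radius $R''$. On the ball of radius $R''+1$, the inverse of each earlier block is $(t,z)\mapsto(t,z/\Lambda)+O(\ell^{1/2})$, by \eqref{Tb} and Step 1. Since $L\ell^{1/2}\to0$, the orbit lies in this ball at the beginning of every earlier block. Step 1 bounds it at the intermediate times.

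\emph{Step 3: estimates of high order.} On the ball of radius $R'$ we have $\|D\hat g_n^{-1}\|\le1+O(\ell^{1/2})$ for every step. This follows from \eqref{low} and the form of the three moves. The charts and their inverses have derivatives of norm at most $2$. So, for small $\ell$, Lemma \ref{label}(2) applies with $r+2$ in place of $r$ to all labels $\theta_n(\ell\tau)$ with $|\tau|\le R$. This gives (3).

It also shows that $\theta_{n+1}^{-1}g_n\theta_n$ has bounded derivatives up to order $r+2$ at the points $\ell\tau$. Rescaling multiplies a derivative of order $s$ by $\ell^{s-1}$. Hence $\hat g_n-\hat h_n=O(\ell^2)$ in $C^{r+2}$ on each fixed ball. The recursion \eqref{gron} now holds for the $C^{r+1}$ norm, as long as $\epsilon\le1$. We conclude that
\begin{equation}\label{PhiT}
\Phi_l=T_b+O(\ell)\quad\text{in }C^{r+1}\text{ on each fixed ball},
\end{equation}
with a constant that is uniform for $|b_\nu|\le\ell^{1/2}$. The same argument gives $\hat g_0=\id+O(\ell^2)$ in $C^{r+2}$, and so $J_0=O(\ell^2)$.

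\emph{Step 4: choice of the data.} For the $l$-th block, use Lemma \ref{span} to make the $r$-jet of $\sum b_\nu e^{-\beta_\nu}$ equal to $-J_{l-1}$. Then $T_b$ maps the jet $J_{l-1}$ to zero. The action on $r$-jets of graphs depends smoothly on the $r$-jet of the acting map. So \eqref{PhiT} gives $|J_l|\le C\ell$, with $C$ independent of $l$. The next data are therefore $O(\ell)$, hence at most $\ell^{1/2}$ for small $\ell$. This completes the induction and proves (2). Finally, (1) follows from \eqref{PhiT}, because $b_\nu=O(\ell)$.
\end{proof}

\subsection{Contact of arbitrary order}

The symbols in $\A_2$ form an ordinary blender. We use it to bring an image of $S_a$ close to a given leaf.

\begin{lemma}\label{blender}
Let $\gamma$ be a leaf of some $\Pi_n$ whose label satisfies $|c|\le1$. There are graphs
\[
V^N=\{(x,z)=\sigma^N(y,u,a)\},\qquad N\ge1,
\]
with the following properties. We have $|x|\le1$ on $V^N$ and $D\sigma^N=O(\delta)$. The derivatives of $\sigma^N$ of each positive order are bounded independently of $N$ and $\gamma$. The part of $V^N$ over $|y|,|u|\le1$ lies in $F_a^{N+1}(S_a)$. Finally, some point of $\gamma$ has distance tending to zero from $V^N$.
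\end{lemma}

\begin{proof}
For $\alpha\in\A_2$, the map $G_\alpha$ takes a graph over $x\in[-1,1]$ of slope $O(\delta)$ across another such graph, with the same bound on the slope. Its value at $x=0$ changes by $f_\alpha+O(\delta)$. Choosing $\alpha$ with $|z-z_\alpha|\le1/4$ preserves the conditions $|u|\le1$ and $|z|\le1$. Starting from $\gamma$, we obtain in this way an infinite word $\alpha'_1\alpha'_2\dots$ in $\A_2$. By nested intervals, some point of $\gamma$ has a bounded orbit along this word. Put
\[
V^N=G_{\alpha'_1}^{-1}\circ\dots\circ G_{\alpha'_N}^{-1}(V^0).
\]

Up to $O(\delta)$, each $G_\alpha^{-1}$ expands $y,u$ by the factors $\mu,2$ and contracts $x,z$ by the factors $1/\mu,1/2$. It therefore preserves the class of graphs over $(y,u,a)$ with slope $O(\delta)$, $|x|\le1$ and $|z|\le3$. It also contracts the distance in the $(x,z)$ directions from a point to such a graph by a factor of at most $2/3$. This proves the last assertion.

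Apply Lemma \ref{graph} with $e=(y,u,a)$ and $w=(x,z)$. The maps $\psi$ contract $(y,u)$ by a factor of at most $2/3$ and fix $a$. Their compositions thus have uniformly bounded derivatives, and we may take $\kappa=1$. This bounds the derivatives of $\sigma^N$.

The orbit of a point of $V^N$ over $|y|,|u|\le1$ stays over this set, on graphs of the above class. Hence it stays in the inner boxes, and it ends on $F_a(S_a)$.
\end{proof}

\begin{theorem}\label{flat}
Suppose that $(F_a,S_a,K_a)$ carries a controlled horseshoe. Let $r\ge1$, $\eps>0$ and a compact set $A'\subset\inn A$ be given. There are arbitrarily small $\rho>0$ with the following property. For every $a_0\in A'$ there are arbitrarily large $j$, and smooth functions $\bar x(u,a)$, $\Delta(u,a)$ on the cube $|u|\le\rho$, $|a-a_0|_\infty\le\rho$, such that:
\begin{enumerate}
\item[\rm(1)] $|\bar x|<2/\mu$, and $F_a^j(S_a)$ meets $\{y=0\}\subset R_0$ transversally along the arc $u\mapsto(\bar x(u,a),0,u,\Delta(u,a))$;
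\item[\rm(2)] $|D^s\Delta|\le\eps\rho^{\,r-s}$ for $0\le s\le r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the word of Proposition \ref{blocks}, and let $n$ be its length. Apply Lemma \ref{blender} to the leaf of $\Pi_n$ with label $\theta_n(0)$.

We first describe the leaves that meet $V^N$. Since all slopes are $O(\delta)$, each leaf contains exactly one point at which $x$ equals the $x$-component of $\sigma^N(y,u,a)$. Let $Z_N(\tau)$ be the difference between $z$ and the $z$-component of $\sigma^N$ at this point, where $\tau$ is the label. The leaf meets $V^N$ if and only if $Z_N(\tau)=0$. We have $DZ_N=dz+O(\delta)$, and $Z_N(\theta_n(0))\to0$ as $N\to\infty$.

By Proposition \ref{blocks}(3) and Lemma \ref{blender}, the function $\ell^{-1}Z_N(\theta_n(\ell\tau))$ has derivatives $O(\ell)$ of orders $2,\dots,r+2$ for $|\tau|\le10$. Its first derivative is within $1/50$ of $dz$. For small $\ell$ and large $N$, its zero set therefore contains a graph $z=\Delta_{L,N}(t)$ over $|t|\le2$, with $C^{r+2}$ norm at most $1/2$. A subsequence converges in $C^{r+1}$ to a function $\Delta_L$ with $\Delta_L(0)=0$.

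Define $\Delta_{l-1}$ by pulling back the graph of $\Delta_l$ under $\Phi_l$. Suppose that $\|\Delta_l\|_{C^{r+1}}\le1$ on a ball. By Proposition \ref{blocks}(1), the function $\Delta_{l-1}$ is defined on a ball whose radius is smaller by $O(\ell)$, and
\[
\|\Delta_{l-1}\|_{C^{r+1}}\le\Lambda^{-1}+O(\ell)\le1 .
\]
Since $L\ell\to0$, all the $\Delta_l$ are defined for $|t|\le3/2$. They vanish at $0$.

On the unit ball of $\mathcal J$, the action of $\Phi_l^{-1}$ is $O(\ell)$-close in $C^1$ to multiplication by $\Lambda^{-1}$. So its Lipschitz constant is at most $\Lambda^{-1/2}$. It maps $J_l$ to $J_{l-1}$, and the $r$-jet of $\Delta_l$ to that of $\Delta_{l-1}$. The $r$-jet of $\Delta_0$ therefore differs from $J_0$ by at most $2\Lambda^{-L/2}\le2\ell^{r(r+1)}$.

Pull back once more, by $\hat g_0$, which takes the zero jet to $J_0$. We get a function $\hat\Delta$ on $|t|\le1$, with $C^{r+1}$ norm at most $2$ and with $r$-jet $O(\ell^{r(r+1)})$ at $0$. By Taylor's formula,
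\begin{equation}\label{tay}
|D^s\hat\Delta(t)|\le C\ell^{\,r(r+1-s)}\qquad(|t|_\infty\le\ell^r,\ 0\le s\le r).
\end{equation}
Only finitely many maps were used in these pull-backs. Hence, for all large $N$ in the subsequence, the pull-back $\hat\Delta_N$ of $\Delta_{L,N}$ satisfies \eqref{tay} with $2C$ in place of $C$. It is a smooth function. Put
\[
\rho=\ell^{\,r+1},\qquad\Delta(u,a)=\ell\,\hat\Delta_N\big(u/\ell,(a-a_0)/\ell\big).
\]
On the cube of the statement,
\[
|D^s\Delta|\le2C\ell^{\,1-s+r(r+1-s)}=2C\ell\,\rho^{\,r-s}.
\]
This gives (2) when $M$ is large, uniformly in $a_0\in A'$.

The leaf of $\Pi_0$ with label $(u,\Delta(u,a),a)$ is carried across a leaf of $\Pi_n$ that meets $V^N$ in one point. Pulling this point back defines $\bar x(u,a)$, and $|\bar x|<2/\mu$. By Proposition \ref{blocks}(3), all labels along the way are within $O(\ell)$ of the centers of the charts. So the orbit stays in the inner boxes and is a true orbit of $F_a^{-1}$. The graphs $V^N$ and $\Pi_n$ are transverse, because their slopes are small. This proves (1) with $j=n+N+1$, and $N$ can be arbitrarily large.
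\end{proof}

\section{Growth of Novikov incidence coefficients}

We write $\mes$ for Lebesgue measure on $A$, normalized by $\mes A=1$. Throughout this section $(N_j)$ is a given sequence of positive integers.

\subsection{Growth of linking numbers}

For a system and an integer $j_0\ge1$, let $A(j_0)$ be the set of those $a\in A$ for which some $j\ge j_0$ satisfies
\begin{equation}\label{big}
F_a^j(S_a)\cap K_a=\emptyset,\qquad|\lk(F_a^j(S_a),K_a)|>N_j .
\end{equation}
Condition \eqref{big} is open jointly in the system and in $a$.

\begin{proposition}\label{dense}
Suppose that $(F_a,S_a,K_a)$ carries a controlled horseshoe. Let $r,j_0\ge1$ and $\eps>0$. There are smooth families of diffeomorphisms $\Psi_a$, supported in a fixed compact subset of $\inn B_T$ and arbitrarily $C^r$-close to the identity, such that the system $(F_a,S_a,\Psi_a(K_a))$ has $\mes A(j_0)>1-\eps$.
\end{proposition}

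\begin{proof}
We may assume $\eps<1/2$. Choose a cube $A'\subset\inn A$ with $\mes A'>1-\eps/4$. Choose a cut-off function $\chi_1$, supported in $(-1,1)^{1+k}$ and equal to $1$ on $[-\kappa_1,\kappa_1]^{1+k}$, where $\kappa_1<1$ and $\kappa_1^k>1-\eps/4$. Apply Theorem \ref{flat} with a small number $\eps_1$ in place of $\eps$.

For small $\rho$ we can find cubes $D\subset A'$ of side $2\rho$, with disjoint interiors and total measure greater than $1-\eps/2$. For each of them, with center $a_D$, the theorem gives $j_D\ge j_0$ and functions $\bar x_D,\Delta_D$. Put
\[
\chi_D(u,a)=\chi_1\big(u/\rho,(a-a_D)/\rho\big).
\]
Let $D'$ be the cube concentric with $D$ and smaller by the factor $\kappa_1$.

\emph{Creating common arcs.} In $R_0$, translate $z$ by $\sum_D\chi_D\Delta_D$, multiplied by a fixed cut-off function that is supported in $\inn R_0$ and equals $1$ on the inner box. The summands have disjoint supports. By Theorem \ref{flat}(2), this map is $C\eps_1$-close to the identity in $C^r$, with $C$ independent of $\rho$. For $a\in D'$, the image of $K_a$ contains the arc of Theorem \ref{flat}(1) over $|u|\le\rho/2$.

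\emph{Twisting.} The submanifold $\Sigma_a=F_a^{j_D}(S_a)$ is compact and embedded, and it is transverse to $\{y=0\}$ along the arc. So there is $\rho'>0$ such that, for all $a\in D'$, it meets the tube of Section 2.2 over $|u|\le\rho/2$ only in this arc. We also require $|\bar x_D|+\rho'<2/\mu$.

Let $\varphi(u)$ be equal to $0$ for $u\le-\rho/4$ and to $1$ for $u\ge\rho/4$. Fix an integer $I>4/\eps$, and put $w_i=i(2N_{j_D}+1)$ for $1\le i\le I$. For $a\in D$, define the $i$-th version $K_a^i$ by adding to the translation of $z$ the term
\[
\eps_2\,\chi_D(u,a)\,\chi\Big(\frac{x-\bar x_D(u,a)}{\rho'}\Big)e^{2\pi\sqrt{-1}\,w_i\varphi(u)} .
\]
The number $\eps_2>0$ is chosen last, so all these terms are as small in $C^r$ as we wish. By Lemma \ref{twist},
\begin{equation}\label{diff}
|\lk(\Sigma_a,K_a^i-K_a^{i'})|\ge2N_{j_D}+1\qquad(a\in D',\ i\ne i').
\end{equation}

\emph{General position.} Translate all versions by one small vector $\zeta\in\R^d$, with a fixed cut-off inside $B_T$. By compactness, \eqref{diff} persists when $\zeta$ is small. Since $\dim\Sigma_a+\dim K^i_a<d$, for each $a$ almost every $\zeta$ makes all versions disjoint from $\Sigma_a$. By Fubini's theorem we can fix an arbitrarily small $\zeta$ that does so for almost every $a$ in every $D$.

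For such $a\in D'$, inequality \eqref{diff} shows that at most one version has linking number of absolute value at most $N_{j_D}$. Hence, for each $D$, some version satisfies \eqref{big} on a subset of $D'$ of relative measure at least $1-1/I$. Choose this version over $D$. The choices fit together smoothly, because $\chi_D$ vanishes near $\partial D$. The resulting set $A(j_0)$ has measure greater than $(1-\eps/2)(1-\eps/4)^2>1-\eps$.
\end{proof}

\subsection{Gradient flows carrying a controlled horseshoe}

Let $\dim X=m\ge6$, put $d=m-1$, and let $0\ne\xi\in H^1(X;\R)$. Choose an embedded loop with trivial normal bundle on which $\xi$ takes a value $-\xi_0<0$. If necessary, we first replace a loop by its square to make it orientation preserving. Let $B\times S^1$ be a tubular neighborhood, with angle $\vartheta\in\R/\Z$. The class $\xi$ contains a Morse form equal to $-\xi_0\,d\vartheta$ on this solid torus.

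We call $B_S\times[0,\frac12]$ and $B_T\times[0,\frac12]$ the \emph{plugs}. In each plug, modify the function $-\xi_0\vartheta$ on a compact subset of the interior, contained in $\frac18<\vartheta<\frac38$, so as to create a pair of critical points \cite[Lemma 8.2]{Mi}:
\begin{itemize}
\item in the first plug, $q''$ of index $m-2$ and, below it, $q$ of index $m-3$;
\item in the second plug, $q'$ of index $m-3$ and, below it, $p$ of index $m-4$.
\end{itemize}
This defines our Morse form $\omega$ in the class $\xi$. It does not depend on $k$.

On each plug choose a Morse--Smale metric whose negative gradient is $\partial_\vartheta$ outside a compact subset of the same kind. A plug is a product cobordism, so the algebraic number of trajectories from $q'$ to $p$ in it is $\pm1$. The manifold $W^u(q)$ leaves the first plug in a sphere $S^0\subset B_S$ of dimension $d-3$. The manifold $W^s(q')$ enters the second plug in a 2-sphere $K^0\subset B_T$.

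Apply Lemma \ref{model} to these spheres. Let $\bar v^0_a$ be a vector field on $B\times S^1$ with $d\vartheta(\bar v_a^0)=1$, equal to $\partial_\vartheta$ for $0\le\vartheta\le\frac12$ and near the boundary, whose return map to $\vartheta=0$ is $F^0_a$. Let $v^0_a$ be obtained from it by inserting the gradient fields of the plugs. Since $\omega(v_a^0)<0$ away from the zeros, there is a smooth family of metrics $g^0_a$ on $X$ for which $-\operatorname{grad}\omega=v_a^0$ on the solid torus.

Let $(g_a)$ be a family of metrics $C^5$-close to $(g^0_a)$, with negative gradients $v_a$. We associate a system with it as follows.
\begin{itemize}
\item $F_a$ is the return map on $B'$ of $\bar v_a=v_a+\bar v^0_a-v^0_a$.
\item $K_a$ is the sphere in which $W^s(q')$ enters the second plug.
\item $S_a$ is the sphere in which $W^u(q)$ leaves the first plug, moved back to $\vartheta=0$ along $\bar v_a$.
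\end{itemize}
By the stable manifold theorem with parameters \cite{PM}, this system is $C^4$-close to the model and depends continuously on the family. We fix a $C^5$-open neighborhood $\U$ of $(g^0_a)$ so small that the systems of its smooth members carry a controlled horseshoe, and that the following lemma holds.

\begin{lemma}\label{count}
Let $(g_a)\in\U$. All trajectories from $q$ stay in the solid torus. If $g_a$ is Morse--Smale, the algebraic number $n_j(q,p)$ of trajectories from $q$ to $p$ that cross $\{\vartheta=0\}$ exactly $j$ times is
\[
n_j(q,p)=\pm\lk(F_a^j(S_a),K_a).
\]
\end{lemma}

\begin{proof}
The fields $v_a$ and $\bar v_a$ agree along the orbits from $B'\setminus(B_S\cup B_T)$ up to their first return. By Lemma \ref{model}(1), the orbits from $q$ return to $B''$ for as long as they return at all, and so they never meet $B_S$. An orbit of $v_a$ that enters $B_T$ either converges to $q'$ or $p$ inside the plug, or next returns in $B_0$. In the second case all later returns lie in $B_0$. The orbits of $\bar v_a$ through $B_T$ also return in $B_0$ from then on. These statements are stable under small perturbations, since the field is nearly $\partial_\vartheta$ on a shell around each plug. Thus the $j$-th crossings of the orbits from $q$ that lie in $B_T$ are exactly the points of $F_a^j(S_a)\cap B_T$.

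Let $W\subset B_T$ be the set of points that converge to $p$ inside the plug. It is a cooriented 3-manifold, and $W\cup K_a$ is compact. Intersection with $W$ defines a homomorphism $H_{d-3}(\R^d\setminus K_a)\to\Z$. By Alexander duality this group is infinite cyclic, generated by a meridian of $K_a$. A small meridian flows past $q'$ to a sphere close to the unstable sphere of $q'$. Its intersection number with $W$ is therefore $\pm1$. This holds for the model and hence for nearby fields. So the homomorphism is $\pm\lk(\,\cdot\,,K_a)$.

If $g_a$ is Morse--Smale, then $F_a^j(S_a)$ misses $K_a$, because $\ind q=\ind q'$. Its intersection number with $W$ is $n_j(q,p)$.
\end{proof}

Let $\gamma$ denote the class of the core of the solid torus. By Lemma \ref{count}, for suitable lifts of $q$ and $p$ the Novikov incidence coefficient is
\[
n(q,p)=\sum_{j\ge1}n_j(q,p)\,\gamma^j .
\]
This holds on the universal covering and on every regular covering on which $\omega$ is exact. For integral $\xi$ it is the series (1.1) with $t^{\xi_0}$ in place of $t$. If $X$ is orientable and $\xi$ is indivisible, we can take $\xi_0=1$.

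\begin{lemma}\label{real}
Let $(g_a)\in\U$ be smooth and let $5\le r<\infty$. Let $\Psi_a$ be a smooth family of diffeomorphisms supported in a fixed compact subset of $\inn B_T$, and sufficiently $C^{r+1}$-close to the identity. Then there is a smooth family $(g'_a)\in\U$, as $C^r$-close to $(g_a)$ as we wish, that has the same sets $A(j_0)$ as the system $(F_a,S_a,\Psi_a(K_a))$.
\end{lemma}

\begin{proof}
Use flow-box coordinates of $v_a$ in the collar $0<\vartheta<\frac18$ over $B_T$. Add to $v_a$ a field $w_a$, supported in this collar, that inserts the linear isotopy from the identity to $\Psi_a^{-1}$. Then $w_a$ is $C^r$-small. Put $e=-\xi_0^{-1}\partial_\vartheta$, so that $\omega(e)=1$ in the collar. Subtract from the dual metric $g_a^{-1}$ the symmetric tensor
\[
w_a\otimes e+e\otimes w_a-\omega(w_a)\,e\otimes e .
\]
Its contraction with $\omega$ is $w_a$, so the new metric has negative gradient $v_a+w_a$.

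The new system is $(F'_a,S_a,\Psi_a(K_a))$, where $F'_a=F_a$ outside $B_T$. No orbit visits $B_T$ twice, so $(F_a')^j(S_a)$ and $F_a^j(S_a)$ agree in $B_T$. Since $\Psi_a(K_a)$ bounds a chain in $B_T$, condition \eqref{big} is the same for both systems.
\end{proof}

\subsection{The exponential growth conjecture in generic families}

\begin{theorem}\label{main}
Let $X$ be a closed connected manifold of dimension $m\ge6$, and let $0\ne\xi\in H^1(X;\R)$. There is a Morse form $\omega$ in the class $\xi$, with zeros $q,p$ of indices $m-3$ and $m-4$, such that for every $k\ge1$ there is a nonempty $C^5$-open set $\U$ of families $(g_a)_{a\in[-1,1]^k}$ of Riemannian metrics with the following property.

Let $5\le r\le\infty$, and let $(N_j)$ be any sequence. Among the $C^r$ families in $\U$ there is a residual set of families for which, for Lebesgue almost every $a$, the metric $g_a$ is Morse--Smale and
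\[
|n_j(q,p)|>N_j\quad\text{for infinitely many }j .
\]
\end{theorem}

\begin{proof}
Take $\omega$ and $\U$ from Section 4.2. The $C^r$ families in $\U$ form a Baire space. For $i\ge1$, let $\mathcal O_i$ be the set of those families for which $\mes A(i)>1-1/i$.

The set $\mathcal O_i$ is open. Indeed, $A(i)$ contains a compact set of measure greater than $1-1/i$. Since \eqref{big} is jointly open, this compact set is contained in $A(i)$ for all nearby families as well.

The set $\mathcal O_i$ is dense. Smooth families are dense, and every $C^\infty$-neighborhood contains a $C^{r'}$-neighborhood with $r'$ finite. So density follows from Proposition \ref{dense} and Lemma \ref{real}.

Take a family in $\bigcap_i\mathcal O_i$. The sets $A(i)$ decrease with $i$, so each of them has full measure. Thus almost every $a$ satisfies \eqref{big} for infinitely many $j$. By the Appendix, after passing to a smaller residual set, $g_a$ is Morse--Smale for almost every $a$. Lemma \ref{count} completes the proof.
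\end{proof}

\begin{corollary}
For a generic $C^\infty$ family in $\U$ and almost every parameter, the series $n(q,p)$ has radius of convergence zero. The number of trajectories $\Gamma$ from $q$ to $p$ with $|\int_\Gamma\omega|\le T$ is not bounded by any exponential function of $T$.
\end{corollary}

\begin{proof}
Take $N_j=j!$. The trajectories counted by $n_j(q,p)$ number at least $|n_j(q,p)|$, and they satisfy $|\int_\Gamma\omega|=\xi_0j+O(1)$.
\end{proof}

\noindent{\bf Remark.} The perturbations in Lemma \ref{real} and in the Appendix vanish near the zeros of $\omega$. So Theorem \ref{main} also holds in the space of families that are Euclidean in fixed Morse charts around the zeros, which is the setting of \cite{BH}. In that setting, exponential volume growth of the unstable manifolds implies (1.2), by \cite{BH}. Hence this growth condition also fails for almost every parameter.

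\subsection{Application to the dynamics of intersections}

In Arnold's theorem the submanifolds move with the parameters while the diffeomorphism is fixed. The second condition cannot be dropped.

\begin{theorem}\label{inter}
Let $X'$ be a closed manifold of dimension $d\ge5$, and let $k\ge1$. There are embedded spheres $S,Y\subset X'$ of dimensions $d-3$ and $3$, and a nonempty open set $\mathcal V$ of smooth $k$-parameter families of diffeomorphisms of $X'$, with the following property.

Let $(Y_a)$ be any smooth family of embeddings sufficiently $C^4$-close to the constant family $Y$, and let $(N_j)$ be any sequence. For a $C^\infty$-generic family $(F_a)\in\mathcal V$ and almost every $a$, all the intersections $F_a^j(S)\cap Y_a$ are transverse, and
\[
\#\big(F_a^j(S)\cap Y_a\big)>N_j\quad\text{for infinitely many }j .
\]
\end{theorem}

\begin{proof}
Embed $B$ in $X'$. Let $Y$ be a round 3-sphere in $\inn B_T$, let $K^0$ be its equator, and put $S=S^0$. Extend the maps $F_a^0$ of Lemma \ref{model} by the identity, and let $\mathcal V$ be a small $C^4$-neighborhood of this family. If $K_a$ is the equator of $Y_a$, then $(F_a,S,K_a)$ carries a controlled horseshoe.

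Let $\Psi_a$ be $C^1$-small and supported in $\inn B_T$, and put $F'_a=\Psi_a^{-1}\circ F_a$. No orbit visits $B_T$ twice, so $(F'_a)^j(S)$ and $\Psi_a^{-1}(F_a^j(S))$ agree in $B_T$. Moving $K_a$ by $\Psi_a$ can therefore be achieved by perturbing $F_a$ alone. As in the proof of Theorem \ref{main}, a generic family satisfies \eqref{big} infinitely often for almost every $a$.

Now take for $\Psi_a$ a small translation near $Y_a$. By the theorems of Sard and Fubini, almost every such translation makes all the intersections transverse for almost every $a$. Transversality for a given $j$ is an open condition. So the same Baire argument gives transversality for almost every $a$ in a generic family. Finally, $K_a$ bounds a hemisphere of $Y_a$, so a transverse intersection has at least $|\lk(F_a^j(S),K_a)|$ points.
\end{proof}

\section*{Appendix}

We include the form of the Kupka--Smale theorem that was used in the proof of Theorem \ref{main}. The argument is the standard one; compare \cite{PM}.

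\medskip
\noindent{\bf Lemma.} \emph{Let $5\le r\le\infty$. For a generic $C^r$ family in $\U$, the metric $g_a$ is Morse--Smale for almost every $a$.}

\begin{proof}
Choose small disjoint neighborhoods of the zeros, and in them closed local stable and unstable discs that depend continuously on the metric. For an integer $T\ge1$, let $A_T$ be the set of parameters for which the image of every unstable disc under the time-$T$ map is transverse to every stable disc. This condition is open jointly in the family and in $a$. So the set of families with $\mes A_T>1-1/T$ is open. We show that it is dense.

Start with a smooth family. At a zero, its own two discs are transverse. Any other intersection lies on a nonconstant trajectory between zeros. Such a trajectory leaves the chosen neighborhoods, and it crosses some small flow box outside them exactly once. Perturbations of the metric in this box do not change the local discs. By the formula in the proof of Lemma \ref{real}, with any vector field $e$ satisfying $\omega(e)=1$, they move the image of the unstable disc to first order in any direction transverse to the flow.

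The set of intersections, taken over all $a\in A$, is compact. So finitely many such perturbations, with coefficients $s\in\R^N$, suffice to make the following true for all $a$ and all small $s$: the map which sends $s$ and a point of each disc to the time-$T$ image of the first point, paired with the second point, is transverse to the diagonal. By Sard's theorem, for each $a$ almost every small $s$ gives $a\in A_T$. By Fubini's theorem, almost every small $s$ gives $\mes A_T=1$. This proves density.

The sets $A_T$ decrease with $T$. For a family lying in all these open dense sets, $\bigcap_TA_T$ therefore has full measure, and it consists of Morse--Smale parameters.
\end{proof}

\end{document}
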